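\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Cyl{\mathcal{C}}
\def\n{\mathbf{n}}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}

\title[On the Compactness of Embedded Willmore Tori]{\bf On the Compactness of Embedded Willmore Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every sequence of embedded Willmore tori in $\mathbb R^3$ with bounded energy has a subsequence that converges smoothly after M\"obius transformations. The energy bound is arbitrary, and nothing is assumed about the conformal classes. The same holds for immersed Willmore tori with energy bounded by a constant less than $12\pi$. Both statements follow from a description of the only way in which Willmore tori of bounded energy can diverge.
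\end{abstract}

\maketitle

\section{Introduction}

An immersed surface $\Sigma$ in $\R^3$ is called Willmore when it is stationary for the energy
\[
W(\Sigma)=\frac14\int_\Sigma H^2\,dV,
\]
where $H$ is the sum of the principal curvatures. Stereographic images of minimal surfaces in $S^3$ are examples. For closed surfaces, $W$ is invariant under M\"obius transformations.

By a theorem of Choi and Schoen \cite{CS}, the embedded minimal surfaces of a given genus in $S^3$ form a compact set. One would like to know whether embedded Willmore surfaces of given genus and bounded energy are compact modulo the M\"obius group. The difficulty is that the conformal structure may degenerate, and the fourth-order equation has no maximum principle to prevent this.

In this paper we answer the question for tori. The starting point is the work of Li and Yin \cite{LY-ends} on ends of Willmore surfaces, which combines a decay estimate on long annuli with the vanishing of certain residues. On a degenerating torus the residues do not vanish, and we use them to obtain a contradiction.

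\begin{thm}\label{thm:main}
Let $f_k$ be a sequence of Willmore immersions of tori into $\R^3$. Assume that either
\begin{enumerate}
\item every $f_k$ is an embedding and $\sup_k W(f_k)<\infty$, or
\item $\limsup_{k\to\infty}W(f_k)<12\pi$.
\end{enumerate}
Then, after M\"obius transformations and reparametrizations, a subsequence converges in $C^\infty$ to a Willmore immersion of a torus.
\end{thm}

Index plus nullity is M\"obius invariant and upper semicontinuous under smooth convergence, so we obtain the following.

\begin{cor}
For each $\Lambda$, the conformal classes of the embedded Willmore tori with $W\le\Lambda$ lie in a compact subset of the moduli space. The Morse index and the nullity of these tori are bounded in terms of $\Lambda$.
\end{cor}

Theorem \ref{thm:main} comes from a result valid for all immersed tori. By a \emph{minimal sphere} we mean a non-flat conformal harmonic map $x:\hat\C\setminus\{p_1,\dots,p_q\}\to\R^3$ such that $\abs{x}$ is comparable to $\abs{w}^{-n_i}$, $n_i\geq1$, in a coordinate $w$ centered at $p_i$. Branch points are allowed. We write $\mathfrak e(x)=\sum n_i$ for the number of ends, counted with multiplicity. We call $x$ a \emph{bubble} of $(f_k)$ if $\Theta_k\circ f_k\circ\phi_k\to x$ locally smoothly, as maps into $S^3=\R^3\cup\{\infty\}$. Here the $\Theta_k$ are M\"obius transformations, and the $\phi_k$ are conformal embeddings into the tori of domains that exhaust $\C$ or $\C\setminus\{0\}$.

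\begin{thm}\label{thm:alt}
Let $f_k$ be Willmore immersions of tori with $\sup_kW(f_k)<\infty$. Then a subsequence either converges as in Theorem \ref{thm:main}, or has as a bubble a minimal sphere $x$ with $\mathfrak e(x)\geq3$.
\end{thm}

Some restriction on the immersions is necessary in Theorem \ref{thm:main}. Costa's minimal tori with four planar ends \cite{Costa} give immersed Willmore tori of energy $16\pi$ whose conformal classes diverge. Case (1) covers an infinite family of surfaces, since Pinkall \cite{Pinkall} found infinitely many embedded Willmore tori. We do not claim that the limit in case (1) is embedded, as it might touch itself. We also do not treat higher genus, or immersed tori with energy between $12\pi$ and $16\pi$.

Kuwert and Sch\"atzle \cite{KS} proved compactness for Willmore tori with $W\le 8\pi-\delta$, and Bernard and Rivi\`ere \cite{BR} extended this to higher genus. In that range the energy bound itself controls the conformal class; see \cite{SSW} for the degeneration of general immersions at $8\pi$. The closest results to ours are those of Li \cite{Li}, for embedded Willmore surfaces of bounded energy, and of Marque \cite{Marque}, for immersed Willmore tori below $12\pi$. Both assume that the conformal classes stay in a compact set, and Theorem \ref{thm:main} removes this assumption for tori. Our use of embeddedness to exclude bubbles follows the idea of \cite{Li}. The role of residues on degenerating collars was found by Laurain and Rivi\`ere \cite{LR}, and was developed in \cite{LY-3circle,LYZ,Martino}. In particular, \cite{Martino,LYZ} relate the conformal Gauss map on a neck to a geodesic. The slowly rotating necks that we call twisted appear in \cite{LYZ}.

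The main step is to show that a chain of catenoids joined by long necks cannot close up. All the residues together form one bivector $\mu$, which is an infinitesimal M\"obius transformation. We prove that each passage through a group of catenoids moves the mean curvature sphere forward along the flow of $\mu$. We also prove that all twisted necks travel in the same direction along an axis determined by $\mu$. Neither motion can return to its starting point. The analytic input is a decay estimate with sharp exponent (Theorem \ref{thm:decay}), which takes the place of the three-circle theorem of \cite{LY-ends}.

Section \ref{sec:pre} sets up the notation and classifies blow-up limits. Section \ref{sec:decay} proves the decay estimate and applies it to the residue. The theorems are proved in Section \ref{sec:proof}. Three explicit computations are left to the appendix.

\section{Preliminaries}\label{sec:pre}

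\subsection{The structure equations}
We use the M\"obius invariant formalism of Burstall, Pedit and Pinkall \cite{BPP}. Identify $S^3$ with the set of future null rays in Minkowski space $\R^{4,1}$. M\"obius transformations are then the Lorentz transformations that preserve the time orientation.

A conformal immersion $f$, in a coordinate $z=t+i\theta$, has a unique lift $X$ to the future light cone with $\ip{dX}{dX}=dt^2+d\theta^2$. The conformal Gauss map $Y$ is a unit spacelike vector orthogonal to $X,X_t,X_\theta,X_{z\bar z}$. It is unique up to a sign, which we fix by the orientation. Let $N$ be the null vector orthogonal to $X_t,X_\theta,Y$ with $\ip XN=-1$. There are complex functions $\kappa$ (the Hopf differential) and $s$ (the Schwarzian) such that
\begin{equation}\label{eqn:frame}
\begin{aligned}
X_{zz}&=-\tfrac12 sX+\kappa Y, & X_{z\bar z}&=-\abs\kappa^2X+\tfrac12N,\\
Y_z&=2\kappa_{\bar z}X-2\kappa X_{\bar z}, & N_z&=-2\abs\kappa^2X_z-sX_{\bar z}+2\kappa_{\bar z}Y .
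\end{aligned}
\end{equation}
The Willmore, Codazzi and Gauss equations together read
\begin{equation}\label{eqn:willmore}
\kappa_{\bar z\bar z}+\tfrac12\bar s\kappa=0,\qquad
s_{\bar z}=6\kappa\,\partial_z\bar\kappa+2\bar\kappa\,\partial_z\kappa .
\end{equation}
The first of these is equivalent to
\begin{equation}\label{eqn:harmonic}
Y_{tt}+Y_{\theta\theta}+8\abs\kappa^2Y=0 .
\end{equation}

The functions $\pm\kappa$ and $s$ are M\"obius invariant. Rescaling the coordinate by a factor $\rho$ divides them by $\rho$ and $\rho^2$. If $\kappa\equiv0$, then $f$ maps into a round sphere and $s$ is its usual Schwarzian derivative.

We have $|\mathring A|^2dV=8\abs\kappa^2dt\,d\theta$. For a torus, the Gauss--Bonnet formula gives
\begin{equation}\label{eqn:energy}
\int 8\abs\kappa^2\,dt\,d\theta=2W .
\end{equation}
In the round metric of $S^3$ we have $W=\int(1+H^2/4)\,dV$. Hence every M\"obius image of the torus has spherical area at most $W$.

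Put $P=\frac12X+N$ and $G=\frac12X-N$. Then $(P,G,X_t,X_\theta,Y)$ is an orthonormal frame, and $P$ is a point of the hyperbolic space $\mathbb H^4\subset\R^{4,1}$. We write $\Cyl=\C/2\pi i\Z$ for the cylinder.

\begin{lem}\label{lem:compact}
Let $f_k$ be conformal Willmore immersions of domains that exhaust $M=\C$ or $M=\Cyl$, with $\abs{\kappa_k}+\abs{s_k}\le C$. Then all derivatives of $\kappa_k$ and $s_k$ are bounded at unit distance from the boundary, and on unit disks
\begin{equation}\label{eqn:interior}
\norm{\kappa_k}_{C^j(D_{1/2}(z))}\le C_j\norm{\kappa_k}_{L^2(D_1(z))}.
\end{equation}
After Lorentz transformations that take the frames at $z=0$ to a fixed frame, a subsequence converges locally smoothly, together with its frames, to a conformal Willmore immersion of $M$.
\end{lem}

\begin{proof}
The first equation in \eqref{eqn:willmore} bounds $\kappa_k$ in $W^{2,p}_{loc}$ for every $p<\infty$. The second then bounds $s_k$ in $W^{2,p}_{loc}$, and we iterate. Estimate \eqref{eqn:interior} is the interior estimate for the first equation, regarded as a linear equation for $\kappa_k$. The frames converge because they solve the linear system \eqref{eqn:frame}.
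\end{proof}

\subsection{Norms and the residue}
Each $P\in\mathbb H^4$ defines a Euclidean norm $\abs\xi_P^2=\ip\xi\xi+2\ip\xi P^2$ on $\R^{4,1}$, and hence a norm on bivectors. A boost of length $u$ acts on both vectors and bivectors with eigenvalues $e^{u},1,e^{-u}$. So along a unit speed geodesic we have $\abs\xi^2_{P(u)}=c_1e^{2u}+c_2+c_3e^{-2u}$ with $c_i\geq0$. Writing $d$ for the hyperbolic distance, we conclude that
\begin{equation}\label{eqn:norms}
\abs\xi_P\le e^{d(P,P')}\abs\xi_{P'},\qquad P\mapsto\abs\xi_P^2\ \text{ is convex}.
\end{equation}
We also use the thinness of hyperbolic triangles. For $O,P,P'\in\mathbb H^4$, there is a point $R$ on the segment $[P,P']$ with
\begin{equation}\label{eqn:thin}
d(O,R)\le\tfrac12\big(d(O,P)+d(O,P')-d(P,P')\big)+C .
\end{equation}
Bivectors act on vectors by $(a\wedge b)\xi=\ip a\xi b-\ip b\xi a$.

For a function $h$ on $\Cyl$, let $[h](t)$ be its mean over the circle $\{t\}\times S^1$, and let $\tilde h=h-[h]$. We abbreviate $Y(t)=Y(t,0)$ and $P(t)=P(t,0)$. By \eqref{eqn:harmonic}, the \emph{residue}
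\[
\mu=[Y\wedge Y_t]\in\Lambda^2\R^{4,1}
\]
does not depend on $t$. It collects the conserved quantities associated with the M\"obius group (see \cite{Marque-gauss}). The corresponding integral over a curve that bounds a disk is zero.

\subsection{Three computations}
The following lemmas are proved in the appendix. Throughout the paper we write $\sigma=s+\frac12$.

\begin{lem}\label{lem:circle}
Let $f$ be a conformal Willmore immersion of a neighborhood of $\{t\}\times S^1$ in $\Cyl$. Suppose that $\eta=\sup_\theta(\abs\sigma+\abs\kappa+\abs{\kappa_{\bar z}})\le C_0$ on this circle. Then, with $C=C(C_0)$,
\[
\abs{[\sigma]}\le C\eta^2,\qquad \abs{P_t}_P\le1+C\big(\abs\sigma+\abs\kappa^2+\abs{\kappa_{\bar z}}^2\big).
\]
\end{lem}

\begin{lem}\label{lem:cat}
The standard catenoid $(\cosh t\cos\theta,\cosh t\sin\theta,t)$ has $\abs\kappa=\frac12\sech t$, $\sigma=\sech^2t$ and $\mu\neq0$. For $T\geq2$ and $\lambda_T=2T-2\coth T$, it satisfies
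\[
d(P(-T),P(T))\le C,\qquad \abs{Y(T)+Y(-T)+\lambda_T\,\mu Y(-T)}_{P(-T)}\le Ce^{-T},
\]
where $C$ does not depend on $T$.
\end{lem}

The solution of \eqref{eqn:frame} with $\kappa=\sigma=0$ is a twice punctured round sphere,
\begin{equation}\label{eqn:round}
X^0=e^te_++e^{-t}e_-+\cos\theta\,E_1+\sin\theta\,E_2,\qquad P^0=e^te_++e^{-t}e_- .
\end{equation}
Here $e_\pm$ are null with $\ip{e_+}{e_-}=-\frac12$. The vectors $E_1,E_2$ and the constant Gauss map $Y^0$ form an orthonormal basis of $\{e_+,e_-\}^\perp$.

\begin{lem}\label{lem:linear}
Let $\hat\kappa=\alpha e^{-i\theta}+\beta e^{i\theta}$. Suppose that $V:\Cyl\to\R^{4,1}$ satisfies $V_z=2\hat\kappa_{\bar z}X^0-2\hat\kappa X^0_{\bar z}$. Then $\beta=-\bar\alpha$, the vector $\hat v=[V_t]$ is a constant of length $4\abs\alpha$ in the span of $E_1,E_2$, and
\[
[\tilde V\wedge\tilde V_t]=\abs{\hat v}^2\,e_+\wedge e_- .
\]
\end{lem}

\subsection{Blow-up limits}

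\begin{pro}\label{pro:limits}
In Lemma \ref{lem:compact}, suppose that the $f_k$ are restrictions of Willmore tori with $W\le\Lambda$ to conformally embedded domains. Then the limit $f:M\to S^3$ is of one of the following types.
\begin{itemize}
\item[(a)] $\kappa\equiv0$. If $M=\C$, then $s\equiv0$. If $M=\Cyl$, then $f$ is a M\"obius image of $e^{nz}$ for an integer $n\geq1$, and $s\equiv-n^2/2$.
\item[(b)] $M=\Cyl$, and up to a translation in $t$, $f$ is a M\"obius image of the standard catenoid.
\item[(c)] $f$ is a M\"obius image of a minimal sphere $x$ with $\mathfrak e(x)\geq3$.
\end{itemize}
\end{pro}

\begin{proof}
We regard $M$ as $\hat\C$ with one or two punctures. As an immersion into $S^3\subset\R^4$, $f$ has finite area and finite $\int\abs A^2$. By \cite[Theorem 3.1]{KL}, which rests on \cite{MS}, such an immersion extends continuously across each puncture $w=0$, and $\abs{f(w)-f(0)}$ is comparable to $\abs w^n$ for some integer $n\geq1$.

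If $\kappa\equiv0$, then $f$ is a rational map into a round sphere, with critical points only at the punctures. The Riemann--Hurwitz formula gives (a).

Suppose that $\kappa\not\equiv0$. We use Bryant's quartic differential \cite{Bryant},
\[
Q=\ip{Y_{zz}}{Y_{zz}}=4\big(\kappa\kappa_{z\bar z}-\kappa_z\kappa_{\bar z}+\abs\kappa^2\kappa^2\big),
\]
which is holomorphic by \eqref{eqn:harmonic}. Since $\kappa\in L^2(M)$, estimate \eqref{eqn:interior} shows that $Q\to0$ at infinity. Thus $Q\equiv0$.

We recall Bryant's argument that $f$ is then conformally minimal. Where $\kappa\neq0$, the map $Y$ is a conformal immersion whose normal plane in $\{\ip YY=1\}$ is spanned by $X$ and a second null vector $X^*$. As $\ip{Y_{zz}}X=\kappa\neq0$, the equation $Q=0$ forces $\ip{Y_{zz}}{X^*}=0$. Together with \eqref{eqn:harmonic}, this shows that $dX^*$ is parallel to $X^*$. Hence $\ip Yp=0$ on an open set, for a fixed null vector $p$. By unique continuation for \eqref{eqn:harmonic}, this holds on all of $M$. It means that the stereographic projection $x$ of $f$ from $p$ is minimal. By the first paragraph, $x$ is a minimal sphere.

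It remains to consider $\mathfrak e(x)\le2$. If $x$ has one pole, placed at $\infty$, then $x_w=aw+b$ with $a,b\in\C^3$. Conformality makes $a$ and $b$ span an isotropic subspace, so they are parallel and $x$ is flat, which is excluded. If $x$ has two poles, placed at $0$ and $\infty$, then $x_w=a+b/w+c/w^2$ with $b$ real. If $b=0$, then $x$ is flat for the same reason. If $b\ne0$, then $x$ is a catenoid. The residue around each of its ends is nonzero by Lemma \ref{lem:cat}, so both ends are punctures of $M$. This is (b).
\end{proof}

\section{The decay of the Hopf differential}\label{sec:decay}

In this section and in Section \ref{sub:steps}, we consider conformal Willmore immersions $f_k:\Cyl\to S^3$ with the following properties.
\begin{itemize}
\item[(A1)] $f_k(t+L_k,\theta+\varphi_k)=f_k(t,\theta)$, where $L_k\to\infty$ and $\abs{\varphi_k}\le\pi$. The quotient tori have $W\le\Lambda$.
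\item[(A2)] $\abs{\kappa_k}+\abs{s_k}\le C$.
\item[(A3)] No limit of translates $f_k(t_k+\cdot)$, along any subsequence, is of type (c).
\end{itemize}
Our aim is to show that no such sequence exists.

From now on we omit the index $k$ and pass to subsequences freely. Constants do not depend on $k$, and $o(1)$ refers to $k\to\infty$. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ for $a\lesssim b\lesssim a$. By (A2) and Lemma \ref{lem:compact}, the map $P$ is uniformly Lipschitz. So the norms $\abs\cdot_{P(z)}$ at points a bounded distance apart are uniformly equivalent.

\subsection{Catenoids and necks}

\begin{lem}\label{lem:necks}
There are an integer $m\geq1$ and numbers $a_j$, $j\in\Z$, with $a_{j+m}=a_j+L$ and $\ell_j:=a_{j+1}-a_j\to\infty$, for which the following hold. The translates $f(a_j+\cdot)$ converge to the standard catenoid after M\"obius transformations. Moreover,
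\begin{equation}\label{eqn:small}
\lim_{T\to\infty}\limsup_{k\to\infty}\ \sup_{[a_j+T,\,a_{j+1}-T]\times S^1}(\abs\kappa+\abs\sigma)=0 .
\end{equation}
\end{lem}

\begin{proof}
Suppose first that all limits of translates are of type (a). For such a limit, $[X]''=n^2[X]$ is future timelike. Hence, for large $k$, the vector $[X]''(t)$ is future timelike for every $t$. This is impossible because $[X]$ is periodic.

So a catenoid occurs. Each catenoid contributes $8\pi$ to \eqref{eqn:energy}. We can therefore choose a maximal collection of catenoid centers whose mutual distances modulo $L$ tend to infinity. Every limit taken far from these centers is of type (a). Thus, far from the centers, $\kappa$ is small and $s$ is close to the discrete set $\{-n^2/2\}$. Since $s\to-\frac12$ at the ends of a catenoid, continuity gives $n=1$ throughout.
\end{proof}

We call $[a_j,a_{j+1}]$ the $j$-th \emph{neck}. Put $\kappa^\pm=\frac12\kappa\pm\kappa_{\bar z}$, so that $\kappa=\kappa^++\kappa^-$. The first equation in \eqref{eqn:willmore} becomes
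\begin{equation}\label{eqn:system}
\partial_t\kappa^\pm=(-i\partial_\theta\pm1)\kappa^\pm\mp\bar\sigma\kappa .
\end{equation}
When $\sigma=0$, the $n$-th Fourier coefficient of $\kappa^\pm$ is a multiple of $e^{(n\pm1)t}$. We regard $U=(\kappa^+,\kappa^-)$ as a curve in $L^2(S^1;\C^2)$ and split it as $U=U_s+U_0+U_u$, according as the exponent $n\pm1$ is negative, zero or positive. Define
\[
\gamma_j=\abs{U_0\big(\tfrac12(a_j+a_{j+1})\big)},\qquad
\omega(t)=\max\{e^{a_j-t},\,e^{t-a_{j+1}},\,\gamma_j\}\quad\text{for }t\in[a_j,a_{j+1}].
\]
Since $\gamma_j\to0$, the function $\log\omega$ is periodic and $1$-Lipschitz.

\subsection{The decay estimate}

\begin{thm}\label{thm:decay}
For $\abs{t-t'}\le2L$,
\begin{equation}\label{eqn:speed}
d(P(t),P(t'))\le\abs{t-t'}+C .
\end{equation}
Moreover, at every point of $\Cyl$,
\begin{equation}\label{eqn:decay}
\abs{\nabla^l\kappa}\le C_l\,\omega\quad(l\geq0),\qquad \abs{\nabla Y}_P\le C\omega .
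\end{equation}
\end{thm}

\begin{proof}
We work on one neck, translated to $[0,\ell]$, and write $\gamma=\gamma_j$. Let
\[
b(t)=2\sup_\theta\abs{\sigma(t,\theta)},\qquad E(t)=\int_{[t-1,t+1]\times S^1}\abs\kappa^2 .
\]
By \eqref{eqn:energy}, $\int_0^\ell E\le C$.

\emph{Step 1: $\int_0^\ell b\le C$.} By \eqref{eqn:willmore} and \eqref{eqn:interior}, the function $g=\sigma_{\bar z}$ satisfies $\norm{g(t)}_{H^1(S^1)}\le CE(t)$. The Fourier coefficients of $\sigma$ obey $\sigma_n'=n\sigma_n+2g_n$. We integrate from the left for $n<0$ and from the right for $n>0$. This gives
\[
\sup_\theta\abs{\tilde\sigma(t,\theta)}\le C\norm{\tilde\sigma(t)}_{H^1}\le C\Big(e^{-t}+e^{t-\ell}+\int_0^\ell e^{-\abs{t-\tau}}E(\tau)\,d\tau\Big),
\]
and the right side has bounded integral over $[0,\ell]$. Lemma \ref{lem:circle} gives $\abs{[\sigma]}\le C(b^2+E)$. By \eqref{eqn:small}, the term $Cb^2$ can be absorbed outside two intervals of bounded length. This proves Step 1.

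Estimate \eqref{eqn:speed} follows by integrating the bound for $P_t$ in Lemma \ref{lem:circle}.

\emph{Step 2: $\abs U\le C\omega$.} This is an asymptotic integration in the manner of Levinson \cite{Lev}. Fix $T$ so that $b\le\eta:=1/32$ on $I=[T,\ell-T]$ for large $k$. The last term of \eqref{eqn:system} has norm at most $b\abs U$. So for $t\in I$,
\begin{align*}
\abs{U_s(t)}&\le Ce^{-t}+K_s\abs U, & K_sh&=\int_T^te^{\tau-t}bh\,d\tau,\\
\abs{U_u(t)}&\le Ce^{t-\ell}+K_u\abs U, & K_uh&=\int_t^{\ell-T}e^{t-\tau}bh\,d\tau,\\
\abs{U_0(t)}&\le\gamma+K_0\abs U, & K_0h&=\Big|\int_{\ell/2}^tbh\,d\tau\Big| .
\end{align*}
Let $B(t)=\int_{\ell/2}^tb$, and define
\[
w_1=e^{-t+8B},\qquad w_2=e^{t-\ell-8B},\qquad w_3=\gamma e^{8\abs B},\qquad w=w_1+w_2+w_3 .
\]
By Step 1, $w\asymp\omega$. Direct integration gives
\[
K_sw_1\le\tfrac18w_1,\qquad K_uw_2\le\tfrac18w_2,\qquad K_0w_3\le\tfrac18w_3 .
\]
On $I$ we have $w_1'\le-\frac12w_1$, $w_2'\geq\frac12w_2$ and $\abs{w_3'}\le\frac12w_3$. Also $w_1(\ell/2)=w_2(\ell/2)$. Hence
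\[
K_s(w_2+w_3)\le2\eta w,\qquad K_u(w_1+w_3)\le2\eta w,\qquad K_0(w_1+w_2)\le4\eta w .
\]
Adding these bounds, $(K_s+K_u+K_0)w\le\frac12w$. So $S=\sup_I\abs U/w$ satisfies $S\le C+\frac12S$. Outside $I$ the claim is trivial, because there $\omega\geq e^{-T}$.

Now \eqref{eqn:decay} follows from \eqref{eqn:interior} and the formula for $Y_z$ in \eqref{eqn:frame}.
\end{proof}

Put $v(t)=[Y_t](t)$. By \eqref{eqn:decay}, we have $Y(t,\theta)=Y(t)+O(\omega)$ in the norm $\abs\cdot_{P(t)}$. Since $\ip Y{Y_t}=0$, it follows that in this norm
\begin{equation}\label{eqn:mu}
\mu=Y(t)\wedge v(t)+O(\omega^2),\qquad \ip{Y(t)}{v(t)}=O(\omega^2),\qquad \mu Y(t)=v(t)+O(\omega^2).
\end{equation}
In particular, $\abs\mu_{P(t)}\lesssim\omega(t)$.

\subsection{An application to the residue}
The minimum of $\omega$ on the $j$-th neck is $\delta_j=\max\{e^{-\ell_j/2},\gamma_j\}$. It is attained on the interval
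\[
J_j=[a_j+\log(1/\delta_j),\ a_{j+1}-\log(1/\delta_j)].
\]
We call the neck \emph{twisted} if $\abs{J_j}\to\infty$. After passing to a subsequence, every other neck has $\abs{J_j}$ bounded, that is, $\delta_j\asymp e^{-\ell_j/2}$.

\begin{pro}\label{pro:residue}
\begin{enumerate}
\item If the $j$-th neck is twisted, then $\delta_j\asymp\min_r\delta_r$.
\item For all $t$, we have $\abs\mu_{P(t)}\asymp\omega(t)$.
\item If some neck is twisted, there is a $1$-Lipschitz function $h:\mathbb H^4\to\R$ such that, on every twisted neck, $h(P(t))$ increases from the left to the right endpoint of $J_j$ by an amount that tends to $+\infty$.
\end{enumerate}
\end{pro}

\begin{proof}
Consider a twisted neck, and write $\delta=\delta_j=\gamma_j$. Let $t_0\in J_j$ be any sequence whose distance from $\partial J_j$ tends to infinity. Translate $t_0$ to $0$ and normalize the frame there. Then $X\to X^0$, as in \eqref{eqn:round}.

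By \eqref{eqn:decay}, a subsequence of $\kappa/\delta$ converges to a bounded solution $\hat\kappa$ of \eqref{eqn:system} with $\sigma=0$ on all of $\Cyl$. Only the modes of exponent zero are bounded, so $\hat\kappa=\alpha e^{-i\theta}+\beta e^{i\theta}$. Likewise $(Y-Y(0))/\delta$ converges to a map $V$ as in Lemma \ref{lem:linear}. We have the exact identity
\[
\mu=[Y]\wedge[Y_t]+[\tilde Y\wedge\tilde Y_t].
\]
The first term is a decomposable bivector of size $O(\delta)$, and the second is $O(\delta^2)$. Lemma \ref{lem:linear} therefore gives
\begin{equation}\label{eqn:twist}
\delta^{-1}\mu\to Y^0\wedge\hat v,\qquad
\delta^{-3}\mu\wedge\mu\to2\abs{\hat v}^2\,Y^0\wedge\hat v\wedge e_+\wedge e_- .
\end{equation}

If $t_0$ is the midpoint of the neck, then $\hat\kappa\neq0$ by the definition of $\gamma_j$, and so $\hat v\neq0$. Hence the Lorentz invariant quantity $\ip\mu\mu$ is comparable to $\delta^2$. By \eqref{eqn:twist}, it follows that $\hat v\ne0$ for every choice of $t_0$. It also follows that
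\begin{equation}\label{eqn:casimir}
\abs\mu_P^2\geq\ip\mu\mu\gtrsim\delta^2\qquad\text{for every }P\in\mathbb H^4 .
\end{equation}
Since $\abs\mu_{P(t)}\lesssim\omega(t)$ for all $t$, this proves (1).

By Lemma \ref{lem:cat}, $\abs\mu_{P(a_j)}\gtrsim1$. On any neck, \eqref{eqn:norms} and \eqref{eqn:speed} then give $\abs\mu_{P(t)}\gtrsim e^{a_j-t}+e^{t-a_{j+1}}$. This proves (2) on untwisted necks. On twisted necks we use \eqref{eqn:casimir} as well.

For (3), define a bivector $\nu$ by requiring $\ip\nu\xi=\ip{\mu\wedge\mu}{\mu\wedge\xi}$ for all bivectors $\xi$. It depends only on $\mu$, and it does so equivariantly. In each of the normalizations above, \eqref{eqn:twist} gives
\[
\delta^{-4}\nu\to2\abs{\hat v}^4\,e_+\wedge e_- .
\]
The map $e_+\wedge e_-$ has the eigenvalues $\pm\frac12$, with eigenvectors $e_\pm$, and its other eigenvalues are zero. So for large $k$, the eigenvalue of $\nu$ with least real part is simple, real and negative. Let $p$ be an eigenvector for it. It is null, because $\nu$ is skew. The line $\R p$ does not depend on the neck or on $t_0$, and in each normalization it converges to $\R e_-$.

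The Busemann function $h(P)=\log\abs{\ip Pp}$ is $1$-Lipschitz. By \eqref{eqn:round},
\[
\frac d{dt}\Big|_{t=t_0}h(P(t))\to\frac{\ip{e_+-e_-}{e_-}}{\ip{e_++e_-}{e_-}}=1 .
\]
The sequence $t_0$ was arbitrary. So this derivative is at least $\frac12$ on $J_j$, except within a bounded distance of $\partial J_j$, where it is bounded. This proves (3).
\end{proof}

By \eqref{eqn:mu} and Proposition \ref{pro:residue}(2), whenever $\omega(t)\to0$ we have
\begin{equation}\label{eqn:v}
\abs{v(t)}_{P(t)}\asymp\abs{\mu Y(t)}_{P(t)}\asymp\omega(t).
\end{equation}

\section{Geometry of a chain of catenoids}\label{sec:proof}

\subsection{Passing through a group of catenoids}\label{sub:steps}
We keep the assumptions (A1)--(A3).

\begin{defi}\label{def:step}
Let $\epsilon\to0$. A pair of sequences $(t_-,t_+)$ is a \emph{step at level $\epsilon$} if the following hold.
\begin{itemize}
\item[(S1)] $\omega(t_\pm)\asymp\epsilon$ and $d(P(t_-),P(t_+))\le C$.
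\item[(S2)] There are a sign $\varsigma$ and numbers $\lambda\to+\infty$, with $\lambda\lesssim\log(1/\epsilon)$, such that in the norm $\abs\cdot_{P(t_-)}$,
\[
\varsigma Y(t_+)=Y(t_-)+\lambda\,\mu Y(t_-)+O(\epsilon).
\]
\end{itemize}
\end{defi}

In the norm of (S2) we have $\mu=O(\epsilon)$, and $\epsilon^2\log^2(1/\epsilon)=O(\epsilon)$. Two consequences are immediate. First, by \eqref{eqn:decay}, a step remains a step if we move $t_\pm$ by bounded amounts or replace $\epsilon$ by a comparable level. Second, if $(t_1,t_2)$ and $(t_2,t_3)$ are steps at level $\epsilon$, then so is $(t_1,t_3)$, and the numbers $\lambda$ add.

The next lemma carries a step outward along the two adjacent necks.

\begin{lem}\label{lem:transport}
Let $(t'_-,t'_+)$ be a step at level $\epsilon'$, and let $D\geq0$. Suppose that
\[
\omega(t'_\pm\pm u)\asymp\epsilon'e^{-u}\qquad\text{for }0\le u\le D,
\]
and that $D\le L$. Then $(t_-,t_+)=(t'_--D,\,t'_++D)$ is a step at level $\epsilon=\epsilon'e^{-D}$.
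\end{lem}

\begin{proof}
Let $O=P(t'_-)$ and $P_\pm=P(t_\pm)$. By \eqref{eqn:speed} and (S1), $d(O,P_\pm)\le D+C$. By \eqref{eqn:thin}, there is $R\in[P_-,P_+]$ with
\[
d(O,R)\le D-\tfrac12d(P_-,P_+)+C .
\]
Proposition \ref{pro:residue}(2) and the two properties in \eqref{eqn:norms} give
\[
\epsilon'e^{-d(O,R)}\lesssim\abs\mu_R\le\max\abs\mu_{P_\pm}\lesssim\epsilon'e^{-D}.
\]
Hence $d(P_-,P_+)\le C$. This proves (S1).

Let $\varsigma,\lambda'$ be the data of the given step. On the right-hand interval $[t'_+,t_+]$ we replace $Y$ by $\varsigma Y$. This changes neither $\mu$ nor \eqref{eqn:harmonic}, and it lets us take $\varsigma=1$.

By \eqref{eqn:mu} and \eqref{eqn:v}, there is a constant vector $Z$ with
\[
\abs Z_O\lesssim1/\epsilon',\qquad\ip{Y(t'_-)}Z=0,\qquad\ip{v(t'_-)}Z=1 .
\]
Put $y=\ip YZ$. From (S2) and \eqref{eqn:mu} we get $v(t'_+)=v(t'_-)+O(\lambda'\epsilon'^2)$. Therefore
\[
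[y](t'_-)=O(1),\qquad[y](t'_+)=\lambda'+O(1),\qquad[y]'(t'_\pm)=1+o(1).
\]

At $t=t'_\pm\pm u$, we have $\abs Z_P\lesssim e^u/\epsilon'$ by \eqref{eqn:speed}, and $\abs{\nabla Y}_P\lesssim\epsilon'e^{-u}$ by \eqref{eqn:decay}. So $\abs{\nabla y}\le C$, and thus $\abs y\lesssim\lambda'+u$. Equation \eqref{eqn:harmonic} now gives
\[
\abs{[y]''}\lesssim\epsilon'^2e^{-2u}(\lambda'+u).
\]
The integral of the right side over $u\geq0$ is $o(1)$. Hence $[y]'=1+o(1)$ on both intervals.

Write $Y_\pm=Y(t_\pm)$, $v_\pm=v(t_\pm)$, $y_\pm=\ip{Y_\pm}Z$ and $p_\pm=\ip{v_\pm}Z$. We have shown that
\begin{equation}\label{eqn:gap}
p_\pm=1+o(1),\qquad y_+-y_-=(\lambda'+2D)(1+o(1)),\qquad\abs{y_\pm}\lesssim l,
\end{equation}
where $l=\log(1/\epsilon)$.

From here on we use the norm $\abs\cdot_{P_-}$, which is equivalent to $\abs\cdot_{P_+}$. In this norm $\abs Z\lesssim1/\epsilon$. We compute the single vector $\mu Z$ from \eqref{eqn:mu}, once at $t_-$ and once at $t_+$:
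\[
y_-v_--p_-Y_-=\mu Z+O(\epsilon)=y_+v_+-p_+Y_++O(\epsilon).
\]
With $\rho=p_-/p_+$, this becomes
\begin{equation}\label{eqn:pencil}
Y_+=\rho Y_-+\frac{y_+v_+-y_-v_-}{p_+}+O(\epsilon).
\end{equation}
The fraction is $O(\epsilon l)$ and $\ip{Y_\pm}{Y_\pm}=1$. So $\rho=1+O(\epsilon l)$, and $Y_+-Y_-=O(\epsilon l)$. By \eqref{eqn:mu},
\[
v_+-v_-=\mu(Y_+-Y_-)+O(\epsilon^2)=O(\epsilon^2l).
\]
Thus \eqref{eqn:pencil} improves to
\[
Y_+=\rho Y_-+\lambda v_-+O(\epsilon),\qquad\lambda=(y_+-y_-)/p_+ .
\]
Taking Lorentz lengths again, and using $\ip{Y_-}{v_-}=O(\epsilon^2)$, we get $\rho=1+O(\epsilon)$. Finally, $\lambda v_-=\lambda\mu Y_-+O(\epsilon)$ by \eqref{eqn:mu}, while $\lambda\to+\infty$ and $\lambda\lesssim l$ by \eqref{eqn:gap}. This proves (S2).
\end{proof}

\begin{pro}\label{pro:block}
Let $i\le j$, and suppose that the necks with index $r$, $i\le r<j$, are untwisted. Let $\epsilon\to0$ satisfy
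\[
\max\{\delta_{i-1},\delta_j\}\lesssim\epsilon,\qquad\epsilon\lesssim\delta_r\quad(i\le r<j).
\]
Then $\big(a_i-\log(1/\epsilon),\ a_j+\log(1/\epsilon)\big)$ is a step at level $\epsilon$.
\end{pro}

\begin{proof}
The first hypothesis gives
\begin{equation}\label{eqn:slope}
\omega(a_i-u)\asymp\omega(a_j+u)\asymp e^{-u}\qquad\text{for }0\le u\le\log(1/\epsilon).
\end{equation}
We argue by induction on $j-i$.

Let $i=j$. For each fixed $T$, the estimates of Lemma \ref{lem:cat} hold for $f(a_i+\cdot)$ when $k$ is large, with a constant independent of $T$. So we can choose $T\to\infty$ so slowly that these estimates still hold and $T\le\log(1/\epsilon)$. Then $(a_i-T,a_i+T)$ is a step at level $e^{-T}$, with $\varsigma=-1$ and $\lambda=\lambda_T$. By \eqref{eqn:slope}, Lemma \ref{lem:transport} carries it to level $\epsilon$.

Let $i<j$. Choose $r$ with $i\le r<j$ for which $\delta_r$ is smallest, and put $\epsilon'=\delta_r$. The induction hypothesis applies to the pairs of indices $(i,r)$ and $(r+1,j)$ at level $\epsilon'$. The first of the resulting steps ends at the left endpoint of $J_r$, and the second begins at the right endpoint. Since $\abs{J_r}$ is bounded, they combine into the step
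\[
\big(a_i-\log(1/\epsilon'),\ a_j+\log(1/\epsilon')\big)
\]
at level $\epsilon'$. If $\epsilon'\le\epsilon$, the two levels are comparable and we are done. Otherwise we apply Lemma \ref{lem:transport} with $D=\log(\epsilon'/\epsilon)$, using \eqref{eqn:slope}.
\end{proof}

\begin{pro}\label{pro:noclose}
No sequence satisfies \textup{(A1)--(A3)}.
\end{pro}

\begin{proof}
Let $\epsilon=\min_j\delta_j$. By (A1), $P(t+L)=P(t,-\varphi)$ and $Y(t+L)=Y(t,-\varphi)$. Hence
\begin{equation}\label{eqn:period}
d(P(t),P(t+L))\le C,\qquad\abs{Y(t+L)-Y(t)}_{P(t)}\lesssim\omega(t).
\end{equation}

\emph{Case 1: no neck is twisted.} Choose $r$ with $\delta_r=\epsilon$, and let $t$ be the right endpoint of $J_r$. Apply Proposition \ref{pro:block} with $i=r+1$ and $j=r+m$. Since $\abs{J_r}$ is bounded, it shows that $(t,t+L)$ is a step at level $\epsilon$. By (S2) and \eqref{eqn:period},
\[
(\varsigma-1)Y(t)=\lambda\,\mu Y(t)+O(\epsilon).
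\]
The right side tends to zero, so $\varsigma=1$. Then $\lambda\abs{\mu Y(t)}_{P(t)}\lesssim\epsilon$. This contradicts \eqref{eqn:v}, because $\lambda\to\infty$.

\emph{Case 2: some neck is twisted.} Let $r<r'$ be consecutive indices of twisted necks. By Proposition \ref{pro:residue}(1), $\delta_r\asymp\delta_{r'}\asymp\epsilon$. So Proposition \ref{pro:block} applies with $i=r+1$ and $j=r'$. By (S1), the values of $P$ at the right endpoint of $J_r$ and at the left endpoint of $J_{r'}$ are a bounded distance apart.

Let $h$ be the function in Proposition \ref{pro:residue}(3). Between two consecutive twisted intervals, $h(P(t))$ changes by a bounded amount. Across each twisted interval, it increases by an amount tending to $+\infty$. Its total change over one period therefore tends to $+\infty$. This contradicts \eqref{eqn:period}.
\end{proof}

\subsection{The proof of Theorem \ref{thm:alt}}

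\begin{proof}[Proof of Theorem \ref{thm:alt}]
Parametrize the $k$-th torus conformally by
\[
\C/\big(2\pi i\Z+(L_k+i\varphi_k)\Z\big),\qquad L_k\geq\sqrt3\,\pi,\quad\abs{\varphi_k}\le\pi .
\]
Then $\kappa_k$ and $s_k$ are functions on the torus. Let $\rho_k=\max(\abs{\kappa_k}+\abs{s_k}^{1/2})$, and let $z_k$ be a point where the maximum is attained. After passing to a subsequence, one of three cases occurs.

Suppose that $\rho_k\to\infty$. Lemma \ref{lem:compact} applies to $f_k(z_k+z/\rho_k)$ on the disks $\abs z<\rho_k$, which embed in the tori. The limit is defined on $\C$ and has $\abs\kappa+\abs s^{1/2}=1$ at the origin. By Proposition \ref{pro:limits}, it is of type (c), which gives the required bubble.

Suppose that $\rho_k$ and $L_k$ are bounded. Then the lattices subconverge to a lattice. By Lemma \ref{lem:compact}, after M\"obius transformations a subsequence converges smoothly to a doubly periodic Willmore immersion of $\C$. A further M\"obius transformation places its image in $\R^3$. This is the first alternative.

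Suppose that $\rho_k$ is bounded and $L_k\to\infty$. Then (A1) and (A2) hold. By Proposition \ref{pro:noclose}, (A3) fails. So there is again a bubble of type (c).
\end{proof}

\subsection{The proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:alt}, it is enough to exclude a bubble $x$ with $\mathfrak e(x)\geq3$. Near an end or a branch point, $x$ has a leading term $\re(aw^{n})$, up to an additive constant, where $a\in\C^3\setminus\{0\}$ is isotropic. Here $n=-n_i$ at the end $p_i$, and $n\geq2$ at a branch point. After rescaling, small annuli around such a point converge smoothly to an $\abs n$-fold covered planar annulus.

\emph{Case (2).} As $R\to\infty$, the end $p_i$ of $x/R$ converges to an $n_i$-fold plane through the origin, which has spherical area $4\pi n_i$. Each $x/R$ is a limit of M\"obius images of pieces of the $f_k$. So its spherical area is at most $\limsup W(f_k)$. Hence $4\pi\,\mathfrak e(x)\le\limsup W(f_k)<12\pi$, a contradiction.

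\emph{Case (1).} An embedded annulus cannot be $C^1$ close to an $n$-fold covered planar annulus with $n\geq2$. Indeed, over a circle in the plane its height would be a $2\pi n$-periodic function $u$. The function $u(\cdot+2\pi)-u$ has mean zero, and any of its zeros is a double point. Since $x$ is a limit of embeddings, it follows that $x$ has no branch points and that each of its ends is embedded.

Transverse self-intersections persist under $C^1$ perturbation, so $x$ has none. Two minimal graphs through a common point either coincide near it or cross transversally at nearby points. Hence the image of $x$ is a properly embedded minimal surface, and $x$ is a finite covering of it. As the ends of $x$ are embedded, this covering extends to an unbranched covering of the compactified image by $\hat\C$. The image is orientable, so the covering has degree one.

Thus $x$ is a complete embedded minimal surface of genus zero and finite total curvature. By the theorem of L\'opez and Ros \cite{LoR}, such a surface is a plane or a catenoid. This contradicts $\mathfrak e(x)\geq3$.
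\end{proof}

\appendix

\section{Computations with the moving frame}

\subsection{Proof of Lemma \ref{lem:circle}}
Put $\varrho=\re\sigma-2\abs\kappa^2$. Taking real and imaginary parts in \eqref{eqn:frame}, we obtain
\begin{align*}
P_t&=(1-\re\sigma-2\abs\kappa^2)X_t+(\im\sigma)X_\theta+4(\re\kappa_{\bar z})Y,\\
P_\theta&=\varrho X_\theta+(\im\sigma)X_t-4(\im\kappa_{\bar z})Y,\\
G_\theta&=(1-\varrho)X_\theta-(\im\sigma)X_t+4(\im\kappa_{\bar z})Y,\\
X_{t\theta}&=(\im\sigma)X-2(\im\kappa)Y,\\
X_{\theta\theta}&=-(1-\varrho)G+\varrho P-2(\re\kappa)Y .
\end{align*}
The first line gives the bound for $P_t$.

For the bound on $[\sigma]$ we may assume that $\eta$ is small. Around the circle, the vectors $P$, $X_t$ and $Y$ vary by $O(\eta)$ in the norm $\abs\cdot_{P(t,0)}$. In particular, $\ip X{P(t,0)}=-1+O(\eta)$ and $\ip Y{P(t,0)}=O(\eta)$. Pairing the identity $[X_{t\theta}]=0$ with $P(t,0)$, we get $[\im\sigma]=O(\eta^2)$.

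Next let $\Xi=G+iX_\theta$ and $\xi(\theta)=\ip{\Xi(t,\theta)}{\bar\Xi(t,0)}$, where the product is extended bilinearly. The vector $\Xi_\theta+i(1-\varrho)\Xi$ is a combination of $P,X_t,Y$ with coefficients $O(\eta)$. Each of these three vectors has product $O(\eta)$ with $\bar\Xi(t,0)$. So
\[
\xi'=-i(1-\varrho)\xi+O(\eta^2).
\]
Since $\xi(2\pi)=\xi(0)=2$, we find $e^{2\pi i[\varrho]}=1+O(\eta^2)$. Hence $[\re\sigma]=O(\eta^2)$. \qed

\subsection{Proof of Lemma \ref{lem:cat}}
Write $\R^{4,1}=\R^3\oplus\operatorname{span}(q_0,q_\infty)$, where $q_0,q_\infty$ are null and $\ip{q_0}{q_\infty}=-1$. Let $\mathbf e_1,\mathbf e_2,\mathbf e_3$ be the standard basis of $\R^3$. For the standard catenoid $x$,
\[
X=\sech t\,\big(q_0+x+\tfrac12\abs x^2q_\infty\big),\qquad Y=\n+h\,q_\infty,
\]
where
\[
\n=(-\sech t\cos\theta,\,-\sech t\sin\theta,\,\tanh t),\qquad h=x\cdot\n=t\tanh t-1 .
\]
The values of $\kappa$ and $\sigma$ follow from the first equation in \eqref{eqn:frame}. Since $[\n\wedge\n_t]=0$,
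\[
\mu=[h_t\n-h\n_t]\wedge q_\infty=\mathbf e_3\wedge q_\infty .
\]
Thus $\mu Y(-T)=-\tanh T\,q_\infty$, and
\[
Y(T)+Y(-T)+\lambda_T\,\mu Y(-T)=-2\sech T\,\mathbf e_1 .
\]

The dilation $x\mapsto e^{-T}x$ corresponds to a Lorentz transformation that fixes $\mathbf e_1$. As $T\to\infty$, the dilated maps $e^{-T}x(\pm T+t,\theta)$ converge smoothly to $\frac12e^{\pm t}(\cos\theta,\sin\theta,0)$. So the images of $P(\pm T)$ under this transformation converge in $\mathbb H^4$. This bounds both $d(P(-T),P(T))$ and $\abs{\mathbf e_1}_{P(-T)}$. \qed

\subsection{Proof of Lemma \ref{lem:linear}}
Let $F=\frac12(E_1-iE_2)$, so that
\[
X^0=(e^te_++e^{-i\theta}\bar F)+(e^{-t}e_-+e^{i\theta}F).
\]
The operator $\partial_{\bar z}$ multiplies $e^t$ and $e^{-i\theta}$ by $\frac12$, and it multiplies $e^{-t}$ and $e^{i\theta}$ by $-\frac12$. Hence
\[
V_z=2\alpha e^{-z}e_--2\beta e^ze_++2\alpha F-2\beta\bar F .
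\]
The mean $[V_z]=\frac12[V_t]$ is real. So $\beta=-\bar\alpha$ and $\hat v=8\re(\alpha F)$, which has length $4\abs\alpha$. Write $\alpha=\abs\alpha e^{i\psi}$. Integrating the terms of mean zero gives
\[
\tilde V=4\abs\alpha\cos(\theta-\psi)\,(e^te_+-e^{-t}e_-).
\]
Therefore $[\tilde V\wedge\tilde V_t]=16\abs\alpha^2\,e_+\wedge e_-$. \qed

\end{document}
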